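\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathcal Q}
\newcommand{\zb}{{\bar z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Stable minimal surfaces of positive genus\\ that are not holomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A holomorphic curve in Euclidean space minimizes area, and so is a stable minimal surface. Micallef \cite{M1,M2} studied the converse for complete oriented surfaces of finite total curvature, possibly with branch points. He proved that such a surface of genus $g$ in $\R^n$, if stable, is holomorphic for an orthogonal complex structure on an affine subspace in two cases: when $n\le4$, and when $g=0$.

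The converse is not true in general. Arezzo and Micallef \cite{AM} found counterexamples in flat tori. Arezzo, Micallef and Pirola \cite{AMP} found complete ones of genus two, in a Euclidean space of dimension more than twenty. This left open the case of genus one, and the question of the dimension in which holomorphicity first fails.

Recent work has enlarged the range of positive results. Fraser and Schoen \cite{FS} proved holomorphicity in genus one, assuming that every finite cover of the surface is also stable, and Li and Wang \cite{LW} extended this to every genus. Sagman and Thalmaier \cite{ST} treated genus zero surfaces that may have infinite total curvature. In $\R^4$ no hypothesis on the curvature is needed \cite{R4}.

We show that Micallef's two cases are the only ones. Our main result, Theorem \ref{main}, gives in every genus $g\ge1$ a complete, stable, non-holomorphic branched minimal surface of finite total curvature in $\R^5$, and a properly embedded one, without branch points, in $\R^7$. In genus one every conformal type occurs. In particular, the hypothesis on covers in the theorem of Fraser and Schoen cannot be removed.

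The dimension seven is also a threshold. Our examples in $\R^7$ have arbitrarily large total curvature in each genus. By contrast, Theorem \ref{rigidity} says that a stable surface of genus $g\geq 1$ in $\R^6$ is holomorphic as soon as its total curvature is at least $30\pi g$.

We now describe the arguments.

\subsection{Stability and the Gauss map}

The second variation of area depends only on the Gauss map, which we regard as an isotropic line subbundle $T$ of the trivial bundle $\OO^n$ on a closed Riemann surface. Every such subbundle is the Gauss map of a complete branched minimal surface, because the period conditions are linear. In $\R^3$ this point of view is due to Montiel and Ros \cite{MR}. Adjoining a meromorphic function as two further coordinates preserves stability, and a generic function removes the branch points and the self-intersections of our surfaces. So the problem is to find a stable $T\subset\OO^5$ that lies in no constant isotropic subspace.

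\subsection{The two constructions}

Suppose that the surface is a torus, and that $T$ is spanned by a vector $\Phi$ of sections of a line bundle. Stability follows from an inequality between two forms on a finite-dimensional space. One is Hermitian and semipositive, and comes from periods. The other is complex bilinear, with kernel $\Phi(z)\cdot\Phi(w)\,(\wp(z-w)+c)$. For a line bundle of degree four we find a hyperplane on which the bilinear form is as small as we please. A fifth coordinate then enlarges the Hermitian form transversally to this hyperplane, and leaves the bilinear form unchanged.

In genus $g\ge2$ we start from a Gauss map in $\R^3$ of index one. We adjoin a holomorphic coordinate for which the one destabilizing deformation is obstructed by a period.

\subsection{Further comments}

Expressing the second variation through the Dirichlet energy is standard; see \cite{EM}. Its reduction to periods goes back to Ejiri \cite{E}, and a formulation by the Beurling transform appears in \cite{MS}. Multiplication of a quadric by a kernel with a double pole on the diagonal is familiar from the Torelli map \cite{CFG}. The examples of \cite{AM,AMP} also draw their stability from the rigidity of a holomorphic curve. The averaging over constant vectors in Section \ref{sec:rigid} is modeled on \cite{M1}.

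One case is not settled here. We do not know whether there is an example \emph{without branch points} in $\R^5$ or $\R^6$. Theorem \ref{rigidity} bounds the total curvature that it could have.

\section{Preliminaries: the second variation of an isotropic subbundle}

Throughout, $\Sigma$ is a closed connected Riemann surface of genus $g$, and $z$ is a local coordinate. Integrals are over $\Sigma$, with respect to Lebesgue measure in $z$. We write $v\cdot w$ for the complex bilinear product on $\C^n$, so that $|v|^2=v\cdot\bar v$. We often use the identity $\int|G_z|^2=\int|G_\zb|^2$ for smooth maps $G:\Sigma\to\C^n$.

By a \emph{minimal surface} we mean a weakly conformal harmonic map $X:\Sigma\setminus\{p_1,\dots,p_k\}\to\R^n$, $k\ge1$, such that $X_z\,dz$ is meromorphic on $\Sigma$ with a pole at each $p_j$. These are the complete oriented branched minimal surfaces with finite total curvature and finitely many branch points; see \cite{CO,EM}. The \emph{Gauss map} of $X$ is the holomorphic line subbundle $T\subset\OO^n$ generically spanned by $X_z$. It is isotropic, and the total curvature is
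\[
\int|K|\,dA=2\pi d,\qquad d=-\deg T.
\]

We call $X$ \emph{holomorphic} if it lies in an affine subspace and is holomorphic for an orthogonal complex structure on that subspace. Equivalently, $T$ lies in a constant isotropic subspace of $\C^n$. If a vector $\Phi$ spans $T$, this says that $\Phi(z)\cdot\Phi(w)=0$ for all $z,w$.

Let $I\subset\OO^n$ be an isotropic holomorphic subbundle of any rank, with Hermitian projection $\pi_I$. For smooth $W:\Sigma\to\R^n$ put
\[
\Q_I(W)=\int|W_\zb|^2-2|\pi_IW_\zb|^2 .
\]
We call $I$ \emph{stable} if $\Q_I\ge0$. For a complex map $G$, the parallelogram law gives
\begin{equation}\label{complex}
\Q_I(\re G)+\Q_I(\im G)=\int\tfrac12\bigl(|G_z|^2+|G_\zb|^2\bigr)-|\pi_IG_\zb|^2-|\pi_{\bar I}G_z|^2 .
\end{equation}

\begin{lemma}\label{gauss}
A minimal surface is stable if and only if its Gauss map is stable.
\end{lemma}

\begin{proof}
Let $W$ vanish near the ends and the branch points. In an orthonormal frame, the second derivative of the area element of $X+tW$ is $|(dW)^\perp|^2+2\det(dW)^\top$. This equals $|dW|^2$ minus twice the squared norm of the anticonformal part of $(dW)^\top$. So the second variation of area is $4\Q_T(W)$. The form $\Q_T$ is continuous in the Dirichlet norm, and maps vanishing near a given finite set are dense in that norm.
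\end{proof}

In particular it does not matter whether variations may move the branch points. Stability is clearly unaffected by an inclusion $\R^n\subset\R^{n+1}$. Let $E\subset\OO^2$ be the constant line spanned by $(1,i)$.

\begin{lemma}\label{adjoin}
\textup{(a)} If $I'\subset I$, then $\Q_{I'}\ge\Q_I$.

\textup{(b)} For $I\oplus E\subset\OO^{n+2}$ we have $\Q_{I\oplus E}(W,W')=\Q_I(W)$.
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), put $Z=W'_1+iW'_2$. Then
\[
\Q_E(W')=\int\tfrac12\bigl(|Z_z|^2+|Z_\zb|^2\bigr)-|Z_z|^2=0.\qedhere
\]
\end{proof}

Since $I$ is isotropic, the expression $\sigma_z\cdot\tau$ is tensorial and skew in the sections $\sigma,\tau$ of $I$. We call $I$ \emph{horizontal} if it vanishes. Every isotropic line subbundle is horizontal.

\begin{lemma}\label{tangential}
If $I$ is horizontal, then $\Q_I(W+\sigma+\bar\sigma)=\Q_I(W)$ for every smooth section $\sigma$ of $I$.
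\end{lemma}

\begin{proof}
Holomorphicity gives $\sigma_\zb\in I$, and horizontality gives $\pi_I\bar\sigma_\zb=0$. Hence the bilinear form of $\Q_I$, evaluated on $\sigma+\bar\sigma$ and any real $W$, is
\[
\re\int(\bar\sigma-\sigma)_\zb\cdot W_z=-\re\int(\bar\sigma-\sigma)\cdot W_{z\zb}=0.\qedhere
\]
\end{proof}

\section{Stability on a torus}\label{sec:torus}

Let $\Sigma=\C/\Gamma$, with flat coordinate $z$ and area $A$. Let $\mathsf G$ be a Green's function, normalized by $\mathsf G_{z\zb}=\delta_0-1/A$. Away from $0$ the function $\mathsf G_{zz}$ is holomorphic, and its principal part at $0$ is $-1/(\pi z^2)$. So it equals $-(\wp+c)/\pi$ for a constant $c$ depending only on $\Gamma$. If $\psi$ is smooth with mean value $m$, then $G=\mathsf G_z*\psi$ satisfies
\begin{equation}\label{beurling}
G_\zb=\psi-m,\qquad G_z(z)=-\frac1\pi\,\mathrm{p.v.}\!\int_w\bigl(\wp(z-w)+c\bigr)\psi(w).
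\end{equation}

Let $L$ be a line bundle and $V=H^0(\Sigma,L)$. Let $\Phi\in V^n$ be nowhere zero, with $\Phi\cdot\Phi=0$. It spans an isotropic subbundle $T\cong L^{-1}$. The symmetric section $\Phi(z)\cdot\Phi(w)$ of $L\boxtimes L$ vanishes on the diagonal, and therefore vanishes there to second order. Thus
\[
S(z,w)=\bigl(\wp(z-w)+c\bigr)\,\Phi(z)\cdot\Phi(w)
\]
belongs to $H^0(L\boxtimes L)=V\otimes V$. We regard $S$ as a bilinear form on $V^*$.

\begin{proposition}\label{criterion}
Suppose that $|S(\ell,\ell)|\le\frac\pi A|\ell(\Phi)|^2$ for every $\ell\in V^*$. Then $T$ is stable.
\end{proposition}

\begin{proof}
Given $W$, put $\psi=\pi_TW_\zb=\mu\Phi$, where $\mu$ is a smooth section of $L^{-1}$. Define $\ell\in V^*$ by $\ell(s)=\int\mu s$. The mean value of $\psi$ is $\ell(\Phi)/A$. With $G$ as in \eqref{beurling}, and since $\int G_z=0$, we get
\[
\int|G_\zb|^2=\int|\psi|^2-\frac{|\ell(\Phi)|^2}{A},\qquad
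\int G_z\cdot G_\zb=\int G_z\cdot\psi=-\frac1\pi S(\ell,\ell).
\]
Put $U=\re G$. The hypothesis gives
\begin{equation}\label{half}
\int|U_\zb|^2=\frac12\int|G_\zb|^2+\frac12\re\int G_z\cdot G_\zb\le\frac12\int|\psi|^2 .
\end{equation}
On the other hand,
\[
\int|\psi|^2=\int W_z\cdot\psi=\int W_z\cdot G_\zb=-\int W_{z\zb}\cdot G .
\]
Taking real parts, $\int|\psi|^2=\int W_z\cdot U_\zb$. The Cauchy--Schwarz inequality and \eqref{half} now give $2\int|\psi|^2\le\int|W_\zb|^2$.
\end{proof}

\section{Stable Gauss maps in five dimensions}

\subsection{Genus one}

We keep the notation of Section \ref{sec:torus}, and take $L=\OO(4[0])$. Then $V$ has the basis $1,x,x^2,y$, where $x=\wp$ and $y=\wp'$. The next lemma follows from the addition theorem, and is proved in Appendix \ref{app}.

\begin{lemma}\label{diagonal}
There are a basis $v_0,\dots,v_3$ of $V$ and distinct numbers $t_0,\dots,t_3$ such that $\sum_jv_j^2=0$ on $\Sigma$ and
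\[
\bigl(\wp(z-w)+c\bigr)\sum_jv_j(z)v_j(w)=\sum_jt_jv_j(z)v_j(w).
\]
\end{lemma}

The eigenvalues of a real symmetric matrix interlace those of its compression to a hyperplane. Over $\C$ there is no such restriction.

\begin{lemma}\label{compression}
Let $t_0,\dots,t_3,\tau_1,\tau_2,\tau_3$ be distinct complex numbers, and let $D=\operatorname{diag}(t_j)$. There is a complex orthogonal matrix $O$ such that the upper left $3\times3$ block of $O^tDO$ is $\operatorname{diag}(\tau_k)$.
\end{lemma}

\begin{proof}
Choose $\xi\in\C^4$ so that
\[
r(\lambda):=\frac{\prod_k(\lambda-\tau_k)}{\prod_j(\lambda-t_j)}=\sum_j\frac{\xi_j^2}{\lambda-t_j}.
\]
Letting $\lambda\to\infty$ shows that $\xi\cdot\xi=1$. Put $o_k=(\tau_k-D)^{-1}\xi$. For $k\ne l$,
\[
o_k\cdot\xi=r(\tau_k)=0,\qquad
o_k\cdot o_l=\frac{r(\tau_k)-r(\tau_l)}{\tau_l-\tau_k}=0,\qquad
o_k\cdot o_k=-r'(\tau_k)\ne0 .
\]
Moreover $Do_k=\tau_ko_k-\xi$. Take for the columns of $O$ the three normalized vectors $o_k$, followed by $\xi$.
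\end{proof}

\begin{proposition}\label{genusone}
On every torus there is a basis $s_1,\dots,s_4$ of $V$ such that
\[
\Phi=(s_1,\ s_2,\ s_3,\ s_4\cosh R,\ is_4\sinh R)
\]
spans a stable isotropic subbundle for all large $R$. Moreover $\Phi(z)\cdot\Phi(w)\not\equiv0$.
\end{proposition}

\begin{proof}
Apply Lemmas \ref{diagonal} and \ref{compression} with $|\tau_k|\le\pi/(2A)$, and put $s_k=\sum_jO_{jk}v_j$. The $s_k$ have no common zero as sections of $L$. For every $R$,
\[
\Phi(z)\cdot\Phi(w)=\sum_ks_k(z)s_k(w)=\sum_jv_j(z)v_j(w).
\]
This is not identically zero, and it vanishes on the diagonal. The form $S$ is independent of $R$, and its matrix in the basis $s_k$ is $O^tDO$.

For $\ell\in V^*$ write $u=(\ell(s_1),\ell(s_2),\ell(s_3))$ and $u_4=\ell(s_4)$. With constants $C,C'$ independent of $R$ and $\ell$,
\[
|S(\ell,\ell)|\le\frac{\pi}{2A}|u|^2+C|u_4|\bigl(|u|+|u_4|\bigr)\le\frac\pi A\bigl(|u|^2+C'|u_4|^2\bigr).
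\]
Since $|\ell(\Phi)|^2=|u|^2+|u_4|^2\cosh2R$, Proposition \ref{criterion} applies once $\cosh2R\ge C'$.
\end{proof}

\subsection{Higher genus}

Let $\Sigma$ be a hyperelliptic curve $y^2=P(x)$ of genus $g\ge2$. Put
\[
\gamma=\bigl(1-x^2,\ i(1+x^2),\ 2x\bigr),\qquad
N=\frac{(2\re x,\ 2\im x,\ |x|^2-1)}{1+|x|^2}.
\]
Then $\gamma$ spans an isotropic subbundle $T_0\subset\OO^3$, and
\begin{equation}\label{normal}
\gamma\cdot N=0,\qquad N_\zb=\frac{2\,\overline{x_z}\,\gamma}{|\gamma|^2},\qquad N_{z\zb}=-|N_z|^2N .
\end{equation}
For $U:\Sigma\to\R^3$ and $v=U\cdot N$, Lemma \ref{tangential} gives
\begin{equation}\label{scalar}
\Q_{T_0}(U)=\Q_{T_0}(vN)=\int|v_z|^2-|N_z|^2v^2 .
\end{equation}

Give $\Sigma$ the metric pulled back by $N$ from the unit sphere. The index and nullity of $x$ are the numbers of Laplace eigenvalues less than $2$ and equal to $2$. We use the theorem of Nayatani and Shoda \cite{NS} that, on the Bolza curve $y^2=x(x^4+1)$, the function $x$ has index one and nullity three.

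\begin{lemma}\label{indexone}
In every genus $g\ge2$ there is a hyperelliptic curve on which $x$ has index one.
\end{lemma}

\begin{proof}
Functions even under the hyperelliptic involution come from the sphere. They contribute index one and nullity three. So it is enough to find curves whose lowest odd eigenvalue exceeds $2$, and the Bolza curve is one.

Given such a curve, add two branch values in a disc of radius $r$ about a regular value $q$. This raises the genus by one, and we claim that it preserves the property for small $r$. Otherwise, along a sequence $r\to0$, there are odd functions $v_r$ of $L^2$ norm one and Dirichlet energy at most $2$. Outside the discs the new covers agree with the old one. A subsequence therefore converges, weakly in $H^1_{\rm loc}$ away from the two points over $q$, to an odd function $v$ of energy at most $2$. Points are removable for $H^1$. The functions $|v_r|$ descend to the sphere and are bounded there in $H^1$, hence in $L^4$. So no $L^2$ mass concentrates at $q$, and $v$ has norm one. This is a contradiction.
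\end{proof}

\begin{proposition}\label{highergenus}
If $x$ has index one, then $\Phi=(\gamma,\lambda y,i\lambda y)$ spans a stable isotropic subbundle $T\subset\OO^5$ for all large $\lambda>0$. Moreover $\Phi(z)\cdot\Phi(w)=-2\bigl(x(z)-x(w)\bigr)^2\not\equiv0$.
\end{proposition}

\begin{proof}
The last formula is a direct computation. Write the holomorphic form $dx/y$ as $\omega\,dz$. Then $T$ is spanned by $(\omega\gamma,\lambda x_z,i\lambda x_z)$, and $T\subset T_0\oplus E$. Given $W=(U,W_4,W_5)$, put $Z=W_4+iW_5$ and $v=U\cdot N$, and let
\[
\kappa=\int|N_z|^2,\qquad m=\frac1\kappa\int v|N_z|^2 .
\]
Since $x$ has index one, Lemma \ref{adjoin}(b) and \eqref{scalar} give
\begin{equation}\label{loss}
\Q_{T_0\oplus E}(W)\ge-\kappa m^2 .
\end{equation}

Away from finitely many points, define
\[
\alpha=\frac{U_z\cdot\gamma}{|\gamma|},\qquad\beta=\frac{Z_z}{\sqrt2},\qquad p=\omega|\gamma|,\qquad q=\sqrt2\,\lambda x_z .
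\]
Then
\[
\Q_T(W)-\Q_{T_0\oplus E}(W)=2\int|\alpha|^2+|\beta|^2-\frac{|p\alpha+q\beta|^2}{|p|^2+|q|^2}
=2\int\frac{|\bar q\alpha-\bar p\beta|^2}{|p|^2+|q|^2}.
\]
By Stokes' theorem $\int\bar\omega Z_z=0$. Together with \eqref{normal}, this gives
\[
\int\frac{\bar q\alpha-\bar p\beta}{|\gamma|}=\frac\lambda{\sqrt2}\int U_z\cdot N_\zb=\frac{\lambda\kappa m}{\sqrt2},
\qquad
\int\frac{|p|^2+|q|^2}{|\gamma|^2}=\int|\omega|^2+\frac{\lambda^2\kappa}2 .
\]
By the Cauchy--Schwarz inequality,
\[
\Q_T(W)-\Q_{T_0\oplus E}(W)\ge\frac{\lambda^2\kappa^2m^2}{\int|\omega|^2+\lambda^2\kappa/2}.
\]
If $\lambda^2\kappa\ge2\int|\omega|^2$, the right side is at least $\kappa m^2$. Adding \eqref{loss} gives $\Q_T(W)\ge0$.
\end{proof}

\section{From Gauss maps to complete surfaces}

In Propositions \ref{genusone} and \ref{highergenus}, the vector $\Phi$ is the image of $(1,x,x^2,y)$ under an injective linear map $\C^4\to\C^5$. In particular $T$ determines the point of $\Sigma$, away from the poles of $x$. The image of the linear map is a hyperplane $H$ with equation $\Phi_5=i\theta\Phi_4$ for some real $\theta\ne0$, so $H\ne\bar H$.

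\begin{theorem}\label{main}
Let $\Sigma$ be any torus, or one of the curves of genus $g\ge2$ given by Lemma \ref{indexone}, and let $p\in\Sigma$.
\begin{enumerate}
\item[\textup{(a)}] There is a complete, stable, non-holomorphic branched minimal immersion $X:\Sigma\setminus\{p\}\to\R^5$ of finite total curvature, with finitely many branch points.
\item[\textup{(b)}] For every sufficiently large integer $d$, there is a proper, stable, non-holomorphic minimal embedding $Y:\Sigma\setminus\{p\}\to\R^7$ of total curvature $2\pi d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $T\subset\OO^5$ be the stable subbundle of Proposition \ref{genusone} or \ref{highergenus}.

(a) A section of $K_\Sigma\otimes T(kp)$ is a $\C^5$-valued one-form, holomorphic away from $p$. The dimension of the space of sections tends to infinity with $k$, while the vanishing of all periods on $\Sigma\setminus\{p\}$ imposes at most $10g$ linear conditions. So some nonzero section equals $dF$, with $F$ meromorphic. The map $F$ has its only pole at $p$, and $X=\re F$ is a minimal surface with Gauss map $T$. It is stable by Lemma \ref{gauss}. It is not holomorphic, because $\Phi(z)\cdot\Phi(w)\not\equiv0$.

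(b) We first show that the semialgebraic set
\[
\mathcal Z=\{(z,w):z\ne w,\ X(z)=X(w)\}
\]
has real dimension at most one. The fibers of $X$ are discrete and semialgebraic, hence finite. So if the claim fails, $\mathcal Z$ contains the graph of a diffeomorphism $\sigma$ between two discs that are free of branch points and of poles of $x$. Since $X\circ\sigma=X$, the map $\sigma$ is holomorphic or antiholomorphic. In the first case $T_{\sigma(z)}=T_z$, which forces $\sigma(z)=z$. In the second case $T_{\sigma(z)}=\overline{T_z}$. The fibers of $T$ over any open set span $H$, so $H=\bar H$. Both are impossible.

Let $k\ge2g+1$ exceed the order of the pole of $F$. The space $H^0(\OO(kp))$ separates points and tangent vectors of $\Sigma\setminus\{p\}$. For each $(z,w)\in\mathcal Z$, the equation $f(z)=f(w)$ has real codimension two in this space. Hence a generic $f\in H^0(\OO(kp))$ separates all the pairs in $\mathcal Z$. It also has a pole of order exactly $k$, and $df\ne0$ at the branch points of $X$. For such an $f$,
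\[
Y=\re\,(F,\ f,\ if)
\]
is a proper injective conformal harmonic immersion.

The Gauss map of $Y$ is contained in $T\oplus E$, so $Y$ is stable by Lemmas \ref{adjoin} and \ref{gauss}. The last two coordinates contribute nothing to $Y_z(z)\cdot Y_z(w)$, so $Y$ is not holomorphic. Finally, $Y_z\,dz$ has no zeros and one pole, of order $k+1$. Thus $d=2g+k-1$, and $k$ can be any large integer.
\end{proof}

Together with Micallef's theorems \cite{M1,M2} for $g=0$ and for $n\le4$, this gives:

\begin{corollary}
Fix $g\ge0$ and $n\ge3$. The complete oriented stable branched minimal surfaces of genus $g$ in $\R^n$, with finite total curvature and finitely many branch points, are all holomorphic if and only if $g=0$ or $n\le4$.
\end{corollary}

\section{Rigidity below dimension seven}\label{sec:rigid}

The surfaces of Theorem \ref{main}(b) owe their flexibility to the stable bundle $T\oplus E$, which has rank two. We show that large total curvature always produces a stable horizontal bundle of rank two, and that in six dimensions such a bundle forces holomorphicity.

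\begin{lemma}\label{ranktwo}
Let $g\ge1$, and let $T\subset\OO^6$ be a stable isotropic line subbundle of degree $-d$, with $d\ge15g$. Then $T$ lies in a stable horizontal isotropic subbundle $I$ of rank two.
\end{lemma}

\begin{proof}
Let $\Phi$ be a local frame of $T$. A holomorphic section $w$ of $\OO^6/T$ has a smooth lift $G:\Sigma\to\C^6$, and $G_\zb\in T$. For this $G$, the right side of \eqref{complex} is $-\int|\pi_{\bar T}G_z|^2$. Stability therefore gives $G_z\cdot\Phi=0$. This condition is independent of the lift, and we write it as
\begin{equation}\label{sections}
w_z\cdot\Phi=0 .
\end{equation}

The bundle $\OO^6/T$ has rank five and degree $d$. Its twist by a line bundle of degree $-2g$ has Euler characteristic $d-15g+5>0$. So $\OO^6/T$ contains a line subbundle $M$ of degree at least $2g$. Then $H^1(M)=0$, and $M$ has nonzero sections $w$ and $hw$ with $h$ a nonconstant meromorphic function. Applying \eqref{sections} to both gives $w\cdot\Phi=0$.

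Let $I\subset\OO^6$ be the preimage of $M$. We have just seen that the bilinear product on $I$ descends to a map $M^2\to\OO$. This map is zero because $\deg M>0$. Thus $I$ is isotropic, and it is horizontal by \eqref{sections}.

Given $W$, the vanishing of $H^1(I/T)$ provides a smooth section $\sigma$ of $I$ with $\sigma_\zb+\pi_IW_\zb\in T$. For $W'=W+\sigma+\bar\sigma$ this says that $\pi_IW'_\zb\in T$. By Lemma \ref{tangential},
\[
\Q_I(W)=\Q_I(W')=\Q_T(W')\ge0.\qedhere
\]
\end{proof}

\begin{lemma}\label{six}
A stable horizontal isotropic subbundle $I\subset\OO^6$ of rank two lies in a constant isotropic subspace.
\end{lemma}

\begin{proof}
Identify $\C^6$ with $\Lambda^2\C^4$, with its standard Hermitian norm and the bilinear form given by the wedge product. Every isotropic plane is $\ell\wedge\Pi$ for a unique flag $\ell\subset\Pi\subset\C^4$ of dimensions one and three. So $I$ determines holomorphic subbundles $\ell\subset\Pi\subset\OO^4$. Take local unit sections $e$ of $\ell$ and $e'$ of $\Pi^\perp$, and put $\mathcal P=\Pi\cap\ell^\perp$. Then $I=e\wedge\mathcal P$ and $\bar I=\mathcal P\wedge e'$.

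Holomorphicity gives $e_\zb\in\ell$ and $e'_z\in\Pi^\perp$. Horizontality says that $e_z\in\Pi$, and hence $e'_\zb\perp e$. Thus there are $a,b\in\mathcal P$ with
\[
e_z\equiv a\pmod{e},\qquad e'_\zb\equiv b\pmod{e'}.
\]
Let $D$ be the induced connection on the line bundle $\ell\otimes\Pi^\perp\subset\C^4\otimes\C^4$. To a section $\chi\,e\otimes e'$ associate the map $G=\chi\,e\wedge e'$. Then
\[
G_z=(D_z\chi)\,e\wedge e'+\chi\,a\wedge e',\qquad
G_\zb=(D_\zb\chi)\,e\wedge e'+\chi\,e\wedge b .
\]
By \eqref{complex}, stability of $I$ gives
\begin{equation}\label{magnetic}
\int|D_z\chi|^2+|D_\zb\chi|^2-\bigl(|a|^2+|b|^2\bigr)|\chi|^2\ge0 .
\end{equation}

Test this with the orthogonal projections $\chi_t=\langle t,e\otimes e'\rangle$ of constant tensors $t$, where the Hermitian product is linear in the first variable. We have
\[
D_z\chi_t=\langle t,e\otimes b\rangle,\qquad D_\zb\chi_t=\langle t,a\otimes e'\rangle .
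\]
As $t$ runs over an orthonormal basis, the integrands in \eqref{magnetic} add up to zero. So every $\chi_t$ lies in the null space of this nonnegative form, and
\[
(D_zD_\zb+D_\zb D_z)\chi_t+\bigl(|a|^2+|b|^2\bigr)\chi_t=0 .
\]
Fix a point, and let $t$ be the value of $a\otimes b$ there. At that point $t$ is orthogonal to $e\otimes\C^4$ and to $\C^4\otimes e'$, so the equation reduces to $2|a|^2|b|^2=0$.

Hence $a$ or $b$ vanishes on an open set, and $\ell$ or $\Pi$ is constant. Accordingly $I$ lies in the constant isotropic subspace $\ell\wedge\C^4$ or $\Lambda^2\Pi$.
\end{proof}

\begin{theorem}\label{rigidity}
Let $X$ be a stable minimal surface of genus $g\ge1$ in $\R^n$, $n\le6$, possibly branched. If its total curvature is finite and at least $30\pi g$, then $X$ is holomorphic. No such bound exists for any $n\ge7$ and $g\ge1$.
\end{theorem}

\begin{proof}
Regard $X$ as a surface in $\R^6$, and apply Lemmas \ref{gauss}, \ref{ranktwo} and \ref{six}. The last assertion is Theorem \ref{main}(b).
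\end{proof}

\appendix

\section{The addition theorem in diagonal form}\label{app}

We prove Lemma \ref{diagonal}. Write $y^2=4x^3-g_2x-g_3=4\prod_{j=1}^3(x-e_j)$. Let $(x_1,y_1)$ and $(x_2,y_2)$ be the values of $(x,y)$ at $z$ and $w$, and put
\begin{align*}
D_0&=(x_1-x_2)^2,\\
D_1&=2x_1x_2(x_1+x_2)-\tfrac12g_2(x_1+x_2)-g_3,\\
D_2&=\bigl(x_1x_2+\tfrac14g_2\bigr)^2+g_3(x_1+x_2).
\end{align*}
The classical addition formulas are
\[
2D_0\,\wp(z\pm w)=D_1\mp y_1y_2,\qquad D_0\,\wp(z+w)\,\wp(z-w)=D_2 .
\]
For $j=1,2,3$ set
\[
h_j=\prod_{k\ne j}(e_j-e_k)=3e_j^2-\tfrac14g_2,\qquad
q_j(x)=x^2-2e_jx+\tfrac14g_2-2e_j^2 .
\]
The $q_j$ are linearly independent, by a Vandermonde determinant. For $k=0,\dots,6$, the sums $\sum_je_j^k/h_j$ equal $0,\,0,\,1,\,0,\,g_2/4,\,g_3/4,\,g_2^2/16$. Writing $B_j=q_j(x_1)q_j(x_2)/h_j$ and expanding, we find
\[
\sum_jB_j=-2D_0,\qquad\sum_je_jB_j=-D_1,\qquad\sum_j(h_j-e_j^2)B_j=2D_2 .
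\]

For a constant $\rho\notin\{e_1,e_2,e_3\}$ put $B=2D_0\bigl(\wp(z+w)-\rho\bigr)$, which vanishes on the diagonal. The formulas above give
\[
B=-y_1y_2+\sum_j(\rho-e_j)B_j,\qquad
\wp(z-w)\,B=-\rho\,y_1y_2+\sum_j\bigl(h_j+e_j(\rho-e_j)\bigr)B_j .
\]
We may therefore take
\[
v_0=iy,\quad t_0=c+\rho,\qquad
v_j=\sqrt{\frac{\rho-e_j}{h_j}}\;q_j,\quad t_j=c+e_j+\frac{h_j}{\rho-e_j}\quad(j=1,2,3).
\]
For large $\rho$ the four numbers $t_j$ are distinct. \qed

\end{document}
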